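\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\title[The Joseph--Lundgren exponent for arbitrary nonlinearities]{The Joseph--Lundgren exponent for non local semilinear equations with arbitrary nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider stable solutions of $(-\Delta)^su=f(u)$, where $s\in(0,1)$, $n\ge11$ and $f$ is any $C^1$ function. No symmetry is assumed on $u$, and no convexity, monotonicity or sign on $f$. We prove an interior Morrey estimate with the optimal exponent, endpoint included: no such solution is more singular than the radial solution at the fractional Joseph--Lundgren power $p_{n,s}$. For the spectral and the restricted fractional Laplacian in a uniformly convex domain, we deduce that the extremal solution is bounded if $f(t)=o(t^{p_{n,s}})$, and has finitely many singular points if $f(t)=O(t^{p_{n,s}})$.
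\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the strongest singularity that can be produced by stable solutions of
\begin{equation}\label{problem}
(-\Delta)^s u=f(u)\qquad\text{in }B_1\subset\R^n,
\end{equation}
where $s\in(0,1)$ and $f\in C^1(\R)$. The operator $L=(-\Delta)^s$ has Fourier symbol $|\xi|^{2s}$. With $K(x)=c_{n,s}|x|^{-n-2s}$ its kernel, we write
$$
[v]^2_{A}=\frac12\iint_{A\times A}(v(x)-v(y))^2K(x-y)\,dxdy,\qquad
\|v\|_{L^1_s}=\int_{\R^n}\frac{|v|\,dx}{1+|x|^{n+2s}},
$$
as well as $[v]=[v]_{\R^n}$ and $\|v\|^2_{H^s(A)}=\|v\|_{L^2(A)}^2+[v]_A^2$.

\begin{definition}
A stable solution of \eqref{problem} is a distributional solution $u\in L^1_s\cap L^\infty_{loc}(B_1)$ such that $\int f'(u)\psi^2\,dx\le[\psi]^2$ for all $\psi\in C_c^\infty(B_1)$.
\end{definition}

Local boundedness is only a qualitative assumption, and our estimates pass to singular limits. Set $m=(n-2s)/2$. For $n\ge11$, the equation
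\begin{equation}\label{defbeta}
\frac{\Gamma(\frac{n-\beta}2)\,\Gamma(1+s+\frac\beta2)}{\Gamma(\frac{n-\beta}2-s)\,\Gamma(1+\frac\beta2)}
=\frac{\Gamma(\frac{n+2s}4)^2}{\Gamma(\frac{n-2s}4)^2}
\end{equation}
has a unique root $\beta_{n,s}\in(0,m)$, see Lemma \ref{root}. The fractional Joseph--Lundgren exponent is
$$
p_{n,s}=1+\frac{2s}{\beta_{n,s}} .
$$
Our first result shows that these two numbers govern every nonlinearity.

\begin{theorem}\label{thm1}
Let $n\ge11$, $s\in(0,1)$, $\beta=\beta_{n,s}$, $p=p_{n,s}$ and $f\in C^1(\R)$. Let $u$ be a stable solution of \eqref{problem} and $M=\|u\|_{H^s(B_1)}+\|u\|_{L^1_s}$. There are $c_0,C>0$, depending only on $n$ and $s$, such that:

(a) For all $x_0\in B_{1/2}$ and $0<r\le1/4$,
$$
\int_{B_r(x_0)}u^2\,dx+r^{2s}[u]^2_{B_r(x_0)}\le CM^2r^{n-2\beta}.
$$

(b) If $\bar u$ denotes the mean of $u$ over the spheres centered at $x_0\in B_{1/2}$, then
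$$
\int_{B_{1/4}(x_0)}(u-\bar u)^2|x-x_0|^{2\beta-n}\,dx\le CM^2 .
$$

(c) If $|f(t)|\le\kappa|t|^p+C_1$ and $\kappa M^{p-1}\le c_0$, then $\|u\|_{L^\infty(B_{1/2})}\le C(M+C_1)$. In particular, if $f(t)=o(|t|^p)$ as $|t|\to\infty$, then $u$ is bounded in $B_{1/2}$ in terms of $M$ and $f$ only.
\end{theorem}

\begin{remark}
The theorem is optimal. A multiple $U$ of $|x|^{-\beta}$ solves $LU=U^p$ and has locally finite energy. By \eqref{defbeta}, $pU^{p-1}$ is exactly the Hardy potential, so $U$ satisfies the stability inequality. By \cite[Theorem 3.1]{PZ}, on any ball $U$ is the increasing limit, in energy norm, of locally bounded stable solutions of $Lu=\lambda_ju_+^p$ with $\lambda_j\uparrow1$. Hence $\beta$ cannot be lowered in (a), and $o$ cannot be replaced by $O$ in (c). The weight in (b) is not integrable against $U^2$. Thus (b) says that only the radial part of a solution can sustain the maximal rate.
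\end{remark}

We turn to the problem that motivated this work,
\begin{equation}\label{dirichlet}
\cL u=\lambda f(u)\quad\text{in }\Omega,
\end{equation}
where $\Omega$ is a smooth bounded domain. Here $\cL$ is either the $s$-th power of the Dirichlet Laplacian of $\Omega$ (the spectral case), or $L$ acting on functions that vanish outside $\Omega$ (the restricted case). We assume that
\begin{equation}\label{hypf}
f\text{ is smooth and nondecreasing},\qquad f(0)>0,\qquad \lim_{t\to+\infty}f(t)/t=+\infty .
\end{equation}
There is $\lambda^*\in(0,\infty)$ such that \eqref{dirichlet} has a bounded, semi-stable minimal solution $u_\lambda$ for each $\lambda\in(0,\lambda^*)$. As $\lambda\uparrow\lambda^*$, these increase to a weak solution $u^*$, the extremal solution. See \cite[Proposition 1.3]{CDDS} and the remark following it for the spectral case, and \cite{RS} for the restricted case.

\begin{theorem}\label{thm2}
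Let $n\ge11$ and $s\in(0,1)$. Assume \eqref{hypf} and that $\partial\Omega$ has positive principal curvatures. For both choices of $\cL$:

(a) $\int_{\Omega\cap B_r(x_0)}(u^*)^2\,dx\le Cr^{n-2\beta_{n,s}}$ for all $x_0\in\Omega$ and $r>0$. If $\Omega=B_1$, then $u^*(x)\le C|x|^{-\beta_{n,s}}$.

(b) If $f(t)=o(t^{p_{n,s}})$ as $t\to+\infty$, then $u^*\in L^\infty(\Omega)$.

(c) If $f(t)=O(t^{p_{n,s}})$ as $t\to+\infty$, then there are only finitely many points of $\overline\Omega$ near which $u^*$ is unbounded.
\end{theorem}

\begin{remark}
We do not reach the optimal exponent for $n\le10$; the end of Section \ref{sec5} gives what the method yields there. In particular, we do not decide whether convexity of $f$ can be dropped from the low dimensional theorem of Xiao recalled below.
\end{remark}

For the Laplacian, the critical power was found by Joseph and Lundgren \cite{JL}. Cabr\'e and Capella \cite{CC} showed that it controls radial stable solutions for any $f$, and Villegas \cite{V} obtained the endpoint bound. Without symmetry and for $f\ge0$, Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} proved H\"older continuity for $n\le9$ and almost optimal Morrey estimates for $n\ge10$. The optimal ones are due to Peng, Zhang and Zhou \cite{PZZ}.

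For $s<1$, Capella, D\'avila, Dupaigne and Sire \cite{CDDS} treated the spectral problem in the ball under \eqref{hypf}. They proved that $u^*$ is bounded if $n<2(s+2+\sqrt{2s+2})$. Otherwise, their proof gives $u^*\le C|x|^{-\mu}$ for every $\mu>n/2-s-1-\sqrt{n-1}$ (the inequality on $\mu$ is reversed in their statement). This threshold is not sharp but is close: it exceeds $\beta_{n,s}$ by less than $1/(5\sqrt{n-1})$. Their argument depends on radial symmetry, as does its adaptation to the restricted operator by Sanz-Perela \cite{SP}.

The sharp nonradial results that we know of all require a special structure of $f$. Ros-Oton \cite{RO} treated the exponential in symmetric convex domains. D\'avila, Dupaigne and Wei \cite{DDW} classified entire stable solutions for powers below $p_{n,s}$. After the work of Cabr\'e and Sanz-Perela \cite{CS} on $s=1/2$, Xiao \cite{X} proved H\"older estimates for nonnegative convex $f$ in the optimal range of dimensions, which is contained in $n\le9$. In higher dimensions, Peng and Zou \cite{PZ} obtained sharp bounds on the singular set when $f$ is convex and asymptotically of power or exponential type. Under further assumptions they also obtained its local finiteness in the first singular dimension. Theorem \ref{thm1} needs no structure, and Theorem \ref{thm2} adds to \eqref{hypf} only an upper bound on $f$.

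As in \cite{CC,CFRS}, we test stability with a weight times $x\cdot\nabla u$, which eliminates $f$. The resulting quadratic form is diagonalized by the Mellin transform and spherical harmonics, a tool also used in \cite{X}. Its sign depends on an inequality between Gamma functions, in four parameters, which is an equality at the lowest mode. Our main step is to write its logarithm as an average, over imaginary shifts, of the corresponding rational expression for the Laplacian. Jensen's inequality then reduces the problem to algebra.

\section{Preliminaries}
Unless otherwise stated, $c$ and $C$ are positive constants depending only on $n$ and $s$. In this section $\beta\in(0,m)$ is arbitrary and
$$z=m-\beta.$$

\subsection{The Mellin transform}
Let
$$
G(w)=\frac{\Gamma(w+\frac{1+s}2)}{\Gamma(w+\frac{1-s}2)},\qquad
\Lambda_k(\gamma)=4^s\,G\Big(\frac{k+\gamma+s-1}2\Big)\,G\Big(\frac{k+n-s-1-\gamma}2\Big).
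$$
If $Y_k$ is a spherical harmonic of degree $k$ and $0<\Re\gamma<2m$, it is classical that $L(|x|^{-\gamma}Y_k)=\Lambda_k(\gamma)|x|^{-\gamma-2s}Y_k$; see e.g.\ \cite{Y}. The number $H=\Lambda_0(m)$ is the best constant in Hardy's inequality $H\int\psi^2|x|^{-2s}\le[\psi]^2$. Put
$$
F_k(\gamma)=\Big(1+\frac{2s}\gamma\Big)\Lambda_k(\gamma),\qquad F=F_0 .
$$
Then \eqref{defbeta} reads $F(\beta)=H$.

Let $\cH$ be the completion of $C_c^\infty(\R^n\setminus\{0\})$ for the norm $\|v\|_*=[\,|x|^{-z}v\,]$. Since $z<m$, it contains all compactly supported Lipschitz functions. Write $|x|=e^{-t}$ and $W=|x|^\beta v$. Let $W_k$ be the component of $W$ of spherical degree $k$, and $\widehat W_k$ its unitary Fourier transform in $t$. With norms taken in $L^2(S^{n-1})$,
\begin{equation}\label{plancherel}
\|v\|_*^2=\sum_{k\ge0}\int_\R\Lambda_k(m+i\xi)\|\widehat W_k(\xi)\|^2d\xi\ \ge\ H\int_{\R^n}v^2|x|^{2\beta-n}dx .
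\end{equation}
We also have
\begin{equation}\label{weighted}
\iint (v(x)-v(y))^2\min(|x|,|y|)^{-2z}K(x-y)\,dxdy\le C\|v\|_*^2 .
\end{equation}
Indeed, let $\psi=|x|^{-z}v$ and $|x|\le|y|$. Then
$$|x|^{-z}(v(x)-v(y))=\psi(x)-\psi(y)-\psi(y)\big((|y|/|x|)^z-1\big).$$
Since $2z<n$, the integral of $((|y|/|x|)^z-1)^2K(x-y)$ over $|x|\le|y|$ is $C|y|^{-2s}$. Hardy's inequality gives \eqref{weighted}.

\subsection{A quadratic form}
Call \emph{weight} a smooth function $\eta$ on $\R^n\setminus\{0\}$ such that $|x|^j|D^j\eta|\le C_\eta|x|^{-z}$ for $j\le2$. Let $D_x\phi=\operatorname{div}_x(x\phi)$ and, with $K=K(x-y)$,
$$
k_\eta=-\tfrac14D_xD_y\big((\eta(x)-\eta(y))^2K\big)-\tfrac s2D_x\big(\eta(x)^2K\big)-\tfrac s2D_y\big(\eta(y)^2K\big),
$$
$$
Q_\eta(v)=\iint(v(x)-v(y))^2k_\eta(x,y)\,dxdy .
$$

\begin{lemma}\label{form}
We have $|k_\eta|\le CC_\eta^2\min(|x|,|y|)^{-2z}K$, so that $Q_\eta$ is continuous on $\cH$. Moreover,
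\begin{equation}\label{Qid}
Q_\eta(v)=[\eta\,x\cdot\nabla v]^2-\int\eta^2(x\cdot\nabla v)\,(x\cdot\nabla Lv)\,dx
\end{equation}
in each of the following cases:
\begin{itemize}
\item $v\in C_c^\infty(\R^n\setminus\{0\})$;
\item $\eta\in C_c^\infty(\R^n\setminus\{0\})$, $v\in C_c^{1,\alpha}(\R^n)$ with $\alpha>s$, and $Lv$ is $C^1$ near $\operatorname{supp}\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $|x|\le|y|$. If $|y|\ge2|x|$, the operators $D_x$ and $D_y$ preserve the size of each term. If $|y|\le2|x|$, use that $\eta(x)-\eta(y)$ vanishes on the diagonal, and that the last two terms contain $\nabla K$ only through $(\eta(x)^2x-\eta(y)^2y)\cdot\nabla K$. This proves the bound, and continuity follows from \eqref{weighted}.

Let $v$ be smooth and $\phi=x\cdot\nabla v$. Since $L\phi=x\cdot\nabla Lv+2sLv$, the right-hand side of \eqref{Qid} equals
$$
\frac12\iint\phi(x)\phi(y)(\eta(x)-\eta(y))^2K\,dxdy+2s\int\eta^2\phi\,Lv\,dx.
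$$
With $P=(v(x)-v(y))^2$, we have $2\phi(x)\phi(y)=-(x\cdot\nabla_x)(y\cdot\nabla_y)P$ and
$$
\int\eta^2\phi\,Lv\,dx=\frac14\iint K\,\big(\eta(x)^2x\cdot\nabla_x+\eta(y)^2y\cdot\nabla_y\big)P\,dxdy .
$$
Now integrate by parts. The boundary terms are $O(\ep^{2-2s})$ on $|x-y|=\ep$ and $O(\ep^{n-2z})$ on $|x|=\ep$ or $|y|=\ep$, and they vanish at infinity. The second case follows by mollifying $v$.
\end{proof}

The mode $e^{i\xi t}$ of $W$ corresponds to $v=|x|^{-\gamma}$ with $\gamma=\beta+i\xi$. Hence \eqref{Qid}, Plancherel's theorem and density give, for $v\in\cH$,
\begin{equation}\label{symbol}
Q_{|x|^{-z}}(v)=-\sum_{k\ge0}\int_\R(\beta^2+\xi^2)\Lambda_k(m+i\xi)\big(\Re R_k(\xi/2)-1\big)\|\widehat W_k(\xi)\|^2d\xi,
\end{equation}
where
$$
R_k(\tau)=\frac{F_k(\beta+2i\tau)}{\Lambda_k(m+2i\tau)} .
$$

\subsection{The spectral operator}
To treat both operators at once, we consider $u\in L^1_s\cap L^\infty_{loc}(D)$, with $D$ open, such that
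\begin{equation}\label{general}
Lu=f(u)+h\ \text{ in }D,\qquad \int f'(u)\psi^2dx\le[\psi]^2+\iint S(x,y)\psi(x)\psi(y)\,dxdy
\end{equation}
for all $\psi\in C_c^\infty(D)$. Here $h\in C^\infty(D)$ and $S\in C^2(D\times D)$. By the interior Schauder estimates \cite{Si}, $u\in C^{1,\alpha}_{loc}(D)$ for some $\alpha>s$. The inequality extends to all $\psi\in H^s$ with compact support in $D$.

\begin{lemma}\label{spectral}
For both choices of $\cL$, the function $u_\lambda$, extended by zero, satisfies \eqref{general} in $D=\Omega$ with nonlinearity $\lambda f$. The kernel $S$ does not depend on $\lambda$, and $\|h\|_{C^2(U)}\le C_U\|u_\lambda\|_{L^1(\Omega)}$ for $U\Subset\Omega$.
\end{lemma}

\begin{proof}
In the restricted case $h=S=0$. In the spectral case, let $p_t$ and $p_t^\Omega$ be the heat kernels of $\R^n$ and of $\Omega$. Subtracting the semigroup formulas for $\cL$ and $L$ gives $\cL v=Lv+\int_\Omega S(\cdot,y)v(y)\,dy$ in $\Omega$, where
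$$
S(x,y)=\frac s{\Gamma(1-s)}\int_0^\infty(p_t-p_t^\Omega)(x,y)\,t^{-1-s}dt .
$$
For $x\in U$, each $x$-derivative of $p_t-p_t^\Omega$ solves the heat equation in $(y,t)$, with zero initial data and lateral data $O(\min(t,1))$. By the maximum principle it is $O(\min(t,1))$ on $U\times\Omega$. By interior estimates, so are its $y$-derivatives on $U\times U$. The lemma follows with $h=-\int S(\cdot,y)u_\lambda(y)\,dy$.
\end{proof}

\section{An inequality for the Gamma function}\label{sec3}
Let $T$ be a real random variable with density
$$
y\mapsto\frac{\sin\pi s}{s\,(\cosh2\pi y+\cos\pi s)} .
$$
It is symmetric, and a classical residue computation gives
$$
\E\cos(xT)=\frac{\sinh(sx/2)}{s\sinh(x/2)},\qquad \nu:=\E T^2=\frac{1-s^2}{12}\le\min\Big(\frac1{12},\frac{1-s}6\Big).
$$
By Gauss's formula for $\Gamma'/\Gamma$, if $\Re w>0$,
$$
(\log G)'(w)=\int_0^\infty e^{-wx}\frac{\sinh(sx/2)}{\sinh(x/2)}\,dx=s\,\E\frac1{w+iT}.
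$$
Since $w^{-s}G(w)\to1$ as $w\to+\infty$, we obtain
\begin{equation}\label{average}
\log G(w)=s\,\E\log(w+iT)\qquad\text{for }\Re w>0 .
\end{equation}

We introduce the parameters
$$
a=\frac{n-2}4,\qquad b=a-\frac z2=\frac{\beta+s-1}2,\qquad d=z-1,\qquad \delta=\frac{d^2-(n-1)}4,
$$
and $A=a+k/2$. Since $1+2s/(\beta+2i\tau)=G(b+1+i\tau)/G(b+i\tau)$,
$$
R_k(\tau)=\frac{G(A+\frac z2-i\tau)\,G(A-\frac z2+i\tau)\,G(b+1+i\tau)}{G(A+i\tau)\,G(A-i\tau)\,G(b+i\tau)} .
$$
Assume $b>0$. By \eqref{average} and the symmetry of $T$,
\begin{equation}\label{Rrho}
R_k(\tau)=\exp\big(s\,\E\log\rho_k(\tau+T)\big),
\end{equation}
where
$$
\rho_k(y)=\frac{(A+\frac z2-iy)(A-\frac z2+iy)(b+1+iy)}{(A^2+y^2)(b+iy)}
$$
and $\log\rho_k$ is the continuous branch that is real at $y=0$. Expanding the product gives
\begin{equation}\label{rho}
\rho_k(y)=1+\omega\big(bX-\delta+iy(d-X)\big),\qquad \omega=\frac1{A^2+y^2},\quad X=\frac{A^2-a^2}{b^2+y^2}.
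\end{equation}

\begin{lemma}\label{root}
Let $n\ge11$. The equation $F(\beta)=H$ has a unique root in $(0,m)$. At this root $F'(\beta)>0$, $d>0$, and
\begin{equation}\label{bounds}
0<\delta<\tfrac65\nu\le\tfrac1{10},\qquad \delta\le0.086\,(1-s)\frac{d^2}{a^2},\qquad 0.06\,a\le b<a .
\end{equation}
In particular $\beta_{n,s}=n/2-s-1-\sqrt{n-1+4\delta}$.
\end{lemma}

\begin{proof}
We have $F(\beta)=4^sG(b+1)G(2a-b)$, and $\log G$ is increasing and strictly concave. So $F'>0$ on $(0,m-1)$, while $F\ge F(m)>H$ on $[m-1,m]$. This gives uniqueness.

Let $\delta$ range over $[0,\frac65\nu]$, with $d=\sqrt{4a+1+4\delta}$. Since $a\ge9/4$,
$$
\frac ba\ge1-\frac1{2a}-\frac{\sqrt{a+0.35}}a\ge0.06,
$$
so $\beta\in(0,m-1)$ and \eqref{Rrho} applies. It gives $\log(F(\beta)/H)=s\,\E\log|\rho_0(T)|$, where
$$
|\rho_0|^2=1-2\delta\omega+(\delta^2+d^2y^2)\omega^2 .
$$
For $\delta=0$ this expectation is positive. In general, $\log x\le x-1$ and Jensen's inequality give
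\begin{equation}\label{upper}
2\,\E\log|\rho_0(T)|\le-\frac{2\delta}{a^2+\nu}+\frac{\delta^2+d^2\nu}{a^4}.
\end{equation}
For $\delta=\frac65\nu$ the right-hand side is negative, because
$$(1+\nu/a^2)(4a+1+6.24\nu)/a^2\le2.12<2.4.$$
So the root lies in between. At the root, the right-hand side of \eqref{upper} is nonnegative. As $\delta^2\le0.12\nu\le0.012\,d^2\nu$ and $\nu/a^2\le0.017$, we get $\delta\le0.515\,d^2\nu/a^2$. This is the second bound in \eqref{bounds}.
\end{proof}

\begin{prop}\label{gamma}
Let $n\ge11$ and $\beta=\beta_{n,s}$. For all $\tau\in\R$ and $k\ge1$,
$$
\Re R_0(\tau)\ge1+\frac{c\,\tau^2}{(1+\tau^2)^2},\qquad \Re R_k(\tau)\ge1+\frac c{1+\tau^2}.
$$
\end{prop}

\begin{proof}
By \eqref{rho} and \eqref{bounds}, $\Re\rho_k\ge1-\delta\omega\ge0.98$. Hence $\log\rho_k=\ell+i\vartheta$ with $|\vartheta|<\pi/2$. Put $\theta=\E\vartheta(\tau+T)$. The Taylor coefficients of $-\log\cos$ are nonnegative, so $\log\cos(s\theta)\ge s^2\log\cos\theta$. By \eqref{Rrho},
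$$
\frac1s\log\Re R_k(\tau)\ge\Phi:=\E\,\ell(\tau+T)+s\log\cos\theta ,
$$
and it suffices to bound $\Phi$ from below. Since $\log\cos$ is concave,
\begin{equation}\label{jensen}
\Phi\ge\E\,\Psi(\tau+T),\qquad\Psi=s\log\Re\rho_k+(1-s)\log|\rho_k| .
\end{equation}
Clearly $\Psi\ge\log\Re\rho_k$. Also $|\rho_k|^2\ge(1-\delta\omega)^2(1+(\Im\rho_k)^2)$, whence
\begin{equation}\label{Psi}
\Psi\ge-1.03\,\delta\omega+\frac{1-s}2\log\big(1+(\Im\rho_k)^2\big).
\end{equation}

\medskip\noindent{\bf Step 1.} $k\ge1$.
By \eqref{jensen} and Jensen's inequality, it is enough to show that $\Psi(y)\ge c/(1+y^2)$. Let $\Delta=A^2-a^2$. Then $\Delta\ge a$ and $A^2\le(1+a)\Delta\le1.45\,a\Delta$.

Suppose $bX\ge1/8$. Then $bX-\delta\ge bX/5$ and $y^2\le\Delta/X\le8a\Delta$. So $\omega\ge1/(10a\Delta)$ and
$$
\Re\rho_k\ge1+\frac b{50\,a\,(b^2+y^2)},
$$
which gives the claim.

Suppose $bX<1/8$. Then $aX\le25/12$ and $b^2X\le\Delta/8$. Therefore
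$$
\frac{y^2}{A^2}=\frac{\Delta-b^2X}{XA^2}\ge\frac{7/8}{1.45\cdot25/12}\ge0.28,\qquad d-X\ge\sqrt{10}-\frac{25}{27}\ge2.2 .
$$
It follows that $y^2\omega\ge0.21$ and $(\Im\rho_k)^2=y^2\omega^2(d-X)^2\ge\omega$. Since $\omega\le1/7$ and $\delta\le(1-s)/5$, \eqref{Psi} yields
$$\Psi\ge(1-s)\big(\tfrac7{16}-0.21\big)\omega\ge c/y^2.$$

\medskip\noindent{\bf Step 2.} $k=0$ and $|\tau|\ge2/3$.
Now $X=0$ and $(\Im\rho_0)^2=d^2y^2\omega^2\le d^2/(4a^2)\le0.52$. Using $\log(1+x)\ge2x/(2+x)$, \eqref{Psi} and \eqref{bounds}, we find
$$
\Psi\ge(1-s)d^2\big(0.39\,y^2\omega^2-0.09\,\omega/a^2\big).
$$
Let $w=a+i\tau$. From
$$\frac1{w+iT}=\frac1w-\frac{iT}{w^2}-\frac{T^2}{w^2(w+iT)}$$
we get $|\E(w+iT)^{-1}-w^{-1}|\le\nu/(a|w|^2)$. Take real and imaginary parts. With $y=\tau+T$, this gives
$$
\E\,\omega\le\frac{1.02}{|w|^2},\qquad|\E\,y\omega|\ge\frac{|\tau|-\nu/a}{|w|^2}\ge\frac{17}{18}\frac{|\tau|}{|w|^2}.
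$$
Since $\E(y\omega)^2\ge(\E\,y\omega)^2$ and $a^2\tau^2/|w|^2\ge0.4$,
$$
\Phi\ge\frac{(1-s)d^2}{a^2|w|^2}\,(0.34\cdot0.4-0.092)\ge\frac c{1+\tau^2}.
$$

\medskip\noindent{\bf Step 3.} $k=0$ and $|\tau|\le2/3$.
Here \eqref{jensen} loses too much, and we estimate the two terms of $\Phi$ separately. Let $\mu=a+1/2$ and $q_\pm=\mu\pm d/2$. Then $q_-=b+1>1$ and $\rho_0=\omega(q_+-iy)(q_-+iy)$. In particular
$$
\vartheta(y)=\int_{q_-}^{q_+}\frac y{q^2+y^2}\,dq .
$$
With $V=q^2+\tau^2$, the mean of the integrand at $y=\tau+T$ and $y=\tau-T$ is
$$
\frac{\tau\,(V-T^2)}{(V-T^2)^2+4q^2T^2}.
$$
Because $V\le4q^2$, its modulus is at most $|\tau|/V$. Hence $|\theta|\le|\vartheta(\tau)|$.

Next, $\ell(y)-\ell(0)=\int_0^\infty j(x)(1-\cos yx)\,dx/x$, where
$$
j(x)=e^{-q_+x}+e^{-q_-x}-2e^{-ax}\le j_1(x):=e^{-q_+x}+e^{-q_-x}-2e^{-\mu x},\qquad j_1\ge0 .
$$
At the root we have $\E\,\ell(T)=0$. Using $0\le1-\E\cos(xT)\le\nu x^2/2$, we obtain
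\begin{align*}
\E\,\ell(\tau+T)&=\int_0^\infty j(x)(1-\cos\tau x)\,\E\cos(xT)\,\frac{dx}x\\
&\ge\ell(\tau)-\ell(0)-\frac{\nu\tau^2}4\int_0^\infty j_1(x)\,x^3dx .
\end{align*}
Let $r=d/(2\mu)$, so that $r\le\sqrt{a+0.35}/\mu\le0.587$. The function
$$r\mapsto\frac{(1-r)^{-4}+(1+r)^{-4}-2}{r^2}$$
is increasing on $(0,1)$, and it is less than $95$ at $0.587$. Also $a^4/\mu^6$ is decreasing for $a\ge9/4$, hence at most $0.0593$. Thus
$$
\int_0^\infty j_1x^3dx=6\big(q_+^{-4}+q_-^{-4}-2\mu^{-4}\big)\le\frac{6\cdot95\,d^2}{4\mu^6}\le8.5\,\frac{d^2}{a^4}.
$$
Since $\Re\rho_0(\tau)\ge\rho_0(0)$, we have $\ell(\tau)-\ell(0)\ge-\log\cos\vartheta(\tau)$. Altogether,
$$
\Phi\ge(1-s)\Big(-\log\cos\vartheta(\tau)-0.36\,\frac{d^2\tau^2}{a^4}\Big).
$$
Finally, let $x=d^2\tau^2/(a^2+\tau^2)^2$. Then $0.84\,d^2\tau^2/a^4\le x\le0.19$. As $\Re\rho_0\le1$,
$$
-\log\cos\vartheta(\tau)\ge\tfrac12\log(1+x)\ge\frac x{2+x}\ge0.38\,\frac{d^2\tau^2}{a^4}.
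$$
Hence $\Phi\ge c\tau^2$.
\end{proof}

\section{Weighted integrability}
From now on $n\ge11$, $\beta=\beta_{n,s}$ and $p=p_{n,s}$. The form \eqref{symbol} is nonpositive, but it degenerates at $k=0$, $\xi=0$. To control this mode we cut off the weight slowly near the origin. Let $g$ be smooth and nonincreasing, with $g=1$ on $(-\infty,0]$, $g=0$ on $[l,\infty)$ and $\|g'\|_{L^2}^2\le4/l$. For $t_0\in\R$ let
$$
\eta_{t_0}(x)=|x|^{-z}g(t-t_0),\qquad |x|=e^{-t}.
$$
These are weights, with a constant independent of $t_0$.

\begin{lemma}\label{endpoint}
One can choose $g$, depending only on $n$ and $s$, so that the following holds. If $v\in\cH$ and $Q_{\eta_{t_0}}(v)\ge-N^2$ for all $t_0\in\R$, then $v=v_1+v_2$, where $v_1$ is radial and
\begin{equation}\label{decomp}
|v_1|+|x||\nabla v_1|\le CN|x|^{-\beta},\qquad\|v_2\|_*\le CN .
\end{equation}
\end{lemma}

\begin{proof}
Let $t_0\to+\infty$. By dominated convergence, $Q_{|x|^{-z}}(v)\ge-N^2$. Then \eqref{symbol} and Proposition \ref{gamma} give
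$$
\int\frac{\xi^2}{1+\xi^2}\Lambda_0(m+i\xi)\|\widehat W_0\|^2d\xi+\sum_{k\ge1}\int\Lambda_k(m+i\xi)\|\widehat W_k\|^2d\xi\le CN^2 .
$$
Define $w(t)$ by $\widehat w=e^{-\xi^2}\widehat W_0$, and set $v_1=|x|^{-\beta}w(t)$, $v_2=v-v_1$. Then $\|v_2\|_*\le CN$ and $\|w'\|_{H^3(\R)}\le CN$. It remains to bound $\zeta=\beta w+w'$ uniformly.

Fix $t_0$, write $g$ for $g(\cdot-t_0)$ and $Q$ for $Q_{\eta_{t_0}}$, and let $Z=|\zeta(t_0)|$. Since $F(\beta)=H$, \eqref{Qid} and density give
\begin{equation}\label{radial}
Q(v_1)=|S^{n-1}|\big(\langle g\zeta,A_0(g\zeta)\rangle-\langle g^2\zeta,A_1\zeta\rangle\big).
\end{equation}
Here the brackets are taken in $L^2(\R)$, and $A_0$, $A_1$ are the Fourier multipliers with symbols $\Lambda_0(m+i\xi)-H$ and $F(\beta+i\xi)-H$. The first symbol is even. By Taylor's and Stirling's formulas, for all $\xi\in\R$,
$$
|A_0(\xi)|+|A_1(\xi)-iF'(\beta)\xi|\le C\xi^2 .
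$$
On the support of $g'$ we have $|\zeta-\zeta(t_0)|\le C_gN$. Therefore
$$
\|(g\zeta)'\|_{L^2}\le\|g'\|_{L^2}Z+C_gN,\qquad\|(g\zeta)'\|_{H^2}+\|(g^2\zeta)'\|_{H^2}\le C_g(Z+N).
$$
The first bracket in \eqref{radial} is thus at most $CZ^2/l+C_gN^2$. Up to an error $C\|(g^2\zeta)'\|_{L^2}\|\zeta'\|_{L^2}$, the second one equals
$$
F'(\beta)\int g^2\zeta\zeta'\,dt=-\frac{F'(\beta)}2\int(g^2)'\zeta^2dt\ge\frac{F'(\beta)}2Z^2-C_gN(Z+N).
$$
Since $F'(\beta)>0$, we can fix $l$ so large that $Q(v_1)\le-cZ^2+CN(Z+N)$.

By rotation invariance, the cross term $Q(v_1,v_2)$ involves only the spherical mean $w_2$ of $|x|^\beta v_2$. Polarizing \eqref{radial}, we see that it is a multiple of the pairing of $\beta w_2+w_2'$ with
$$
2gA_0(g\zeta)-g^2A_1\zeta-A_1^*(g^2\zeta).
$$
The former has $H^{-1}$ norm at most $CN$, by \eqref{plancherel}. The latter has $H^1$ norm at most $C(Z+N)$, because both symbols are $O(|\xi|(1+|\xi|))$. Finally, $|Q(v_2)|\le CN^2$ by Lemma \ref{form}. So
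$$-N^2\le Q(v)\le-cZ^2+CN(Z+N),$$
and $Z\le CN$.
\end{proof}

The decomposition \eqref{decomp} implies
\begin{equation}\label{morrey}
\int_{B_r}v^2dx+r^{2s}[v]^2_{B_r}\le CN^2r^{n-2\beta}\qquad\text{for all }r>0 .
\end{equation}
For $v_2$ this follows from \eqref{plancherel} and \eqref{weighted}. For $v_1$ it follows from
$$\int_{|y|\ge|x|}(v_1(x)-v_1(y))^2K(x-y)\,dy\le CN^2|x|^{-2\beta-2s}$$
and $\beta<m$.

We now return to \eqref{general}. Fix open sets $U\Subset U'\Subset D$ and a compact set $E\subset U$. Take $\chi,\chi_1\in C_c^\infty(U')$ with $\chi=1$ near $\overline U$ and $\chi_1=1$ near $\operatorname{supp}\chi$. Set
\begin{equation}\label{defM}
M=\|u\|_{H^s(U'\setminus\overline U)}+\|u\|_{L^1_s}+\|h\|_{C^2(U')} .
\end{equation}
Note that the energy is measured only in the collar $U'\setminus\overline U$. Constants may now depend on these sets and on an upper bound for $\|S\|_{C^2(U'\times U')}$, but not on $f$ or $u$.

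\begin{prop}\label{key}
Let $u$ satisfy \eqref{general} and let $x_0\in E$. Then $v=(\chi_1u)(x_0+\cdot)$ satisfies \eqref{decomp} and \eqref{morrey} with $N\le CM$.
\end{prop}

\begin{proof}
Translate so that $x_0=0$, and let $J=\int v^2|x|^{-2z}dx$, which is finite. Near $\operatorname{supp}\chi$ we have $v=u$ and $Lv=f(u)+h_1$, where $h_1=h-L((1-\chi_1)u)$ has $C^2$ norm at most $CM$. In particular $f'(u)\,x\cdot\nabla v=x\cdot\nabla Lv-x\cdot\nabla h_1$ there.

Take $\eta=\chi\eta_{t_0}$ and use $\psi=\eta\,x\cdot\nabla v$ in \eqref{general}. By \eqref{Qid},
$$
0\le Q_\eta(v)+\int\eta^2(x\cdot\nabla v)(x\cdot\nabla h_1)\,dx+\iint S(x,y)\psi(x)\psi(y)\,dxdy .
$$
After integrating by parts to remove the derivatives from $v$, the last two terms are at most
$$CM\int|v||x|^{-2z}dx+C\Big(\int|v||x|^{-z}dx\Big)^2\le C(M^2+J).$$

The kernels $k_\eta$ and $k_{\eta_{t_0}}$ agree when $x$ and $y$ both lie in a fixed neighborhood of $\overline U$. For any other pair, either both points lie outside $\overline U$, or $|x-y|\ge c$. By Lemma \ref{form}, pairs of the first kind contribute at most $CM^2$ to $|Q_\eta(v)-Q_{\eta_{t_0}}(v)|$. Pairs of the second kind contribute at most $CJ$. Hence Lemma \ref{endpoint} applies with $N^2=C(M^2+J)$.

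It remains to absorb $J$. Sum \eqref{morrey} over dyadic balls and use $n-2\beta-2z=2s$. For $0<\ep<1$ this gives
$$
J\le C\ep^{2s}N^2+\ep^{-2z}\|v\|_{L^2}^2 .
$$
Next apply \eqref{morrey} on a ball containing $U'$. Since $H^s$ embeds compactly in $L^2$ on that ball, $\|v\|_{L^2}^2\le\ep'N^2+C_{\ep'}\|v\|_{L^1}^2$ for every $\ep'>0$. Choosing first $\ep$ and then $\ep'$ small, we get $N\le CM$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec5}
The passage to a pointwise bound is a point selection argument in the spirit of \cite{PQS}.

\begin{lemma}\label{bounded}
In the setting of Proposition \ref{key}, let $\mathbf d(x)=\dist(x,\R^n\setminus E)$. There is $c_0>0$ such that, if $|f(u)|\le\kappa|u|^p+C_1$ in $E$ and $\kappa M^{p-1}\le c_0$, then
$$\mathbf d^\beta|u|\le C(M+C_1)\qquad\text{in }E.$$
\end{lemma}

\begin{proof}
Let $\mathbf d^\beta|u|$ attain its maximum at $x$, and put $A=|u(x)|$. We may assume that this maximum is positive. Then $|u|\le2^\beta A$ in $B_{\mathbf d(x)/2}(x)$.

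For $\varrho\le\mathbf d(x)/2$, let $\Gamma_\varrho$ be the fundamental solution of $L$ multiplied by a standard cutoff of $B_\varrho$. Then $L\Gamma_\varrho=\delta_0-\gamma_\varrho$, where $|\gamma_\varrho(y)|\le C\varrho^{2s}(\varrho+|y|)^{-n-2s}$. Therefore
$$u(x)=(\Gamma_\varrho*Lu)(x)+(\gamma_\varrho*u)(x).$$
By \eqref{morrey} and a dyadic decomposition, the last term is at most $CM\varrho^{-\beta}$ in modulus. Hence
$$
A\le C_*\big(\kappa\varrho^{2s}A^p+C_1+M+M\varrho^{-\beta}\big).
$$
Define $\varrho$ by $\varrho^\beta=4C_*M/A$. If $\varrho>\mathbf d(x)/2$, then $\mathbf d(x)^\beta A\le CM$. Otherwise, since $2s=\beta(p-1)$,
$$
A\le C_*\kappa(4C_*M)^{p-1}A+C_*(C_1+M)+A/4 .
$$
For $c_0$ small this gives $A\le C(M+C_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $h=S=0$, $E=\overline B_{3/4}$, $U=B_{4/5}$ and $U'=B_{9/10}$. Part (a) is \eqref{morrey}. Since $v_1$ is radial, $u-\bar u$ coincides in $B_{1/4}(x_0)$ with the nonradial part of $v_2$. So (b) follows from \eqref{decomp} and \eqref{plancherel}. Part (c) is Lemma \ref{bounded}.
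\end{proof}

\begin{remark}
Let $3\le n\le10$ and $1-s<\beta<m$. Then $b>0$ and $\delta<0$, so \eqref{rho} gives $\Re\rho_k\ge1+c/(1+y^2)$ for all $k\ge0$. By \eqref{jensen} and \eqref{symbol}, $Q_{|x|^{-z}}(v)\le-c\|v\|_*^2$. Thus Lemma \ref{endpoint} holds with $v_1=0$. Theorem \ref{thm1} follows for this $\beta$ and $p=1+2s/\beta$, with constants depending also on $\beta$. These exponents are not the optimal ones.
\end{remark}

\section{Proof of Theorem \ref{thm2}}
Throughout, $\lambda^*/2<\lambda<\lambda^*$. Constants may depend on $\Omega$ and $f$, but not on $\lambda$.

\medskip\noindent{\bf Step 1.} Estimates near the boundary.
Consider a half-space $P$ such that the reflection of the cap $\Omega\cap P$ across $\partial P$ lies in $\Omega$. Let $\mathcal C$ be the class of bounded functions $\phi\ge0$ on $\Omega$ whose value at each point of the cap is at most the value at the reflected point. The operator $\cL^{-1}$ preserves $\mathcal C$. In the restricted case, this is the maximum principle for antisymmetric functions; see \cite{RS}. In the spectral case, the Dirichlet heat semigroup preserves $\mathcal C$ by the maximum principle in the cap, and $\cL^{-1}=\Gamma(s)^{-1}\int_0^\infty e^{t\Delta}t^{s-1}dt$.

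The minimal solution is the limit of the iteration $u_{j+1}=\lambda\cL^{-1}f(u_j)$, $u_0=0$. Since $f$ is nondecreasing, $u_\lambda\in\mathcal C$ for every such $P$. In a ball, this shows that $u_\lambda$ is radially nonincreasing.

In general, we use the geometric argument of de Figueiredo, Lions and Nussbaum \cite{FLN} for uniformly convex domains, which relies only on these reflection inequalities. It provides $\ep_0>0$ such that, whenever $\dist(x,\partial\Omega)<\ep_0$, we have $u_\lambda(x)\le u_\lambda$ on a subset of $\{\dist(\cdot,\partial\Omega)>\ep_0/2\}$ of measure at least $c$. On the other hand, testing \eqref{dirichlet} with the first eigenfunction $\varphi_1$ of $\cL$ and using \eqref{hypf} gives $\int u_\lambda\varphi_1\,dx\le C$. Hence
$$
u_\lambda\le C\quad\text{in }\{\dist(\cdot,\partial\Omega)<\ep_0\},\qquad\|u_\lambda\|_{L^1(\Omega)}\le C .
$$
By Lemma \ref{spectral}, $Lu_\lambda$ is uniformly bounded on compact subsets of this strip. On these subsets $u_\lambda$ is then bounded in $C^\alpha$ for some $\alpha>s$, and so in $H^s$.

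\medskip\noindent{\bf Step 2.} Proof of (a) and (b).
Let $U'$, $U$ and $E$ be the sets of points of $\Omega$ whose distance to $\partial\Omega$ is $>\ep_0/4$, $>\ep_0/2$ and $\ge3\ep_0/4$, respectively. By Step 1, the quantity $M$ in \eqref{defM} is bounded independently of $\lambda$. Proposition \ref{key}, Step 1 and monotone convergence give the integral estimate in (a). The pointwise bound in the ball follows by radial monotonicity. Under the assumption of (b), $\kappa$ can be taken arbitrarily small in Lemma \ref{bounded}, and so $u_\lambda\le C$ in $\Omega$.

\medskip\noindent{\bf Step 3.} Proof of (c).
Let $\Sigma$ be the set of points near which $u^*$ is unbounded. By Step 1, it lies in $\{\dist(\cdot,\partial\Omega)\ge\ep_0\}$. Say that a pair of distinct points $x_0,x_1$ has \emph{index} $i\in\mathbb Z$ if $2^{-i-1}<|x_1-x_0|\le2^{-i}$.

Fix $x_0\in\Sigma$, and let $v_1+v_2$ be the decomposition of $u_\lambda$ about $x_0$ given by Proposition \ref{key}. With $O_i=\{2^{-i-2}<|x|<2^{-i+1}\}$, put
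$$
e_i^2=\int_{O_i}v_2^2|x|^{2\beta-n}dx+2^{2zi}[v_2]^2_{O_i}.
$$
By \eqref{plancherel} and \eqref{weighted}, $\sum_ie_i^2\le C$.

Let $x_1\in\Sigma$, and suppose that $(x_0,x_1)$ has index $i\ge i_0$, where $i_0\ge0$ is such that $x_0+O_i\subset U$ for all $i\ge i_0$ and $x_0\in\Sigma$. For $\sigma\le1/8$ and $\varrho=\sigma2^{-i}$, set
$$\tilde u(y)=\varrho^\beta u_\lambda(x_1+\varrho y).$$
This function satisfies \eqref{general} in $B_2$. Its kernel $\tilde S$ is uniformly bounded in $C^2$, and $\|\tilde h\|_{C^2}\le C\varrho^{\beta+2s}$. Since $\beta+2s=\beta p$, its nonlinearity satisfies $|\tilde f(\tilde u)|\le\kappa(|\tilde u|^p+1)$ with a fixed $\kappa$. We claim that
$$
\tilde M:=\|\tilde u\|_{H^s(B_1)}+\|\tilde u\|_{L^1_s}+\|\tilde h\|_{C^2(B_1)}\le C(\sigma^\beta+\sigma^{-n}e_i).
$$
Indeed, $B_{2^{-i-2}}(x_1)\subset x_0+O_i$. In this ball, $v_1$ contributes at most $C\sigma^\beta$ by \eqref{decomp}, and $v_2$ at most $C\sigma^{-n}e_i$. The exterior of the ball contributes at most $C\sigma^{\beta+2s}$ to the $L^1_s$ norm, by \eqref{morrey} and Step 1.

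Fix $\sigma$, and then $e_*>0$, so small that $\kappa\tilde M^{p-1}\le c_0$ whenever $e_i\le e_*$. In that case, Lemma \ref{bounded} gives $u_\lambda\le C\varrho^{-\beta}$ in $B_{\varrho/4}(x_1)$. As $x_1\in\Sigma$, this fails for $\lambda$ close to $\lambda^*$.

Now let $\Sigma'\subset\Sigma$ be finite, and take $\lambda$ close enough to $\lambda^*$ for all pairs in $\Sigma'$. For $x_0\in\Sigma'$, every index $i\ge i_0$ of a pair $(x_0,x_1)$ in $\Sigma'$ satisfies $e_i>e_*$. So each point of $\Sigma'$ has at most $N_0$ different indices, with $N_0$ independent of $\Sigma'$.

If $\Sigma'$ has at least two points, split it into at most $C_n$ subsets of diameter less than $\operatorname{diam}\Sigma'/4$. Each point has a partner in $\Sigma'$ at distance at least $\operatorname{diam}\Sigma'/2$. So within its own subset it has at most $N_0-1$ indices. By induction, $\Sigma'$ has at most $C_n^{N_0}$ points. Hence $\Sigma$ is finite. \qed

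\end{document}
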